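\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\res}{\noindent{\bf Remarks}. }
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\vp}{\varphi}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Three-body point interactions, four-body collapse,\\ and uniqueness for bosons in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the stable zero-range Hamiltonians for bosons in the plane. The two-body boundary condition does not determine the dynamics: three particles admit a further one-parameter family of self-adjoint, semibounded Hamiltonians. Each of these makes four particles collapse, and we find the exact asymptotic density of the collapsing levels. It follows that the known renormalized Hamiltonians are the only stable ones, for every number of particles. The same analysis proves the semisuper Efimov effect predicted by Nishida.
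\end{abstract}

\section{Introduction}

Take $N$ bosons in $\bbR^2$ which feel each other only on contact. Formally the Hamiltonian is
\begin{equation}
-\sum_{i=1}^N \De_i \ -\ g\sum_{i<j}\de(x_i-x_j).
\end{equation}
Once $g$ is renormalized, the delta functions turn into the boundary condition
\begin{equation}\label{bc}
\psi=\xi_{ij}\log\frac{a}{|x_i-x_j|}+o(1)\qquad (x_i-x_j\to0),
\end{equation}
where $a$ is the scattering length. Dell'Antonio, Figari and Teta \cite{DFT94} and Dimock and Rajeev \cite{DR04} constructed a semibounded self-adjoint operator $H_N$ which realizes (\ref{bc}). It has since been obtained as a limit of short range potentials \cite{GQT21}, \cite{GH22}, and Frank and Seiringer \cite{FS26} have found the growth rate of its ground state energy.

We ask whether $H_N$ is the only such operator. Condition (\ref{bc}) says nothing about points where three particles meet. In $\bbR^3$ this matters. Minlos and Faddeev \cite{MF62} showed that three bosons need an extra parameter, and that the energy is then unbounded below, as Thomas \cite{Tho35} had foreseen. In the plane $H_3$ shows neither the Thomas nor the Efimov effect \cite{BT79}. Moreover triple collisions have codimension four, so the Laplacian admits no interaction there. It is natural to expect that $a$ determines everything.

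For $N=3$ this is false. Let $\rho$ be the distance to the triple collision. The singular solution $\rho^{-2}$ of the free problem just fails to be square integrable. The pair interactions multiply it by $|\log\rho|^{-3}$, which makes it square integrable. So there is a three-body point interaction, and it can produce a bound state of arbitrarily low energy (Theorem \ref{three}).

Our main interest is in what this means for more particles. We prove that the new interaction makes four bosons collapse. With a short distance cutoff the levels form a tower in which the numbers $\sqrt{\log|E_n|}$ have mean spacing $\pi\sqrt{2/135}$ (Theorem \ref{four}). We also show that no point interaction among four or more particles exists. The outcome is a classification (Theorem \ref{unique}): \emph{either a system of zero-range Hamiltonians equals $H_N$ for all $N$, or its four-body Hamiltonian is unbounded below.}

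The closest earlier work on the four-body problem is by Nishida \cite{Nis17}. He considered long distances, a resonant three-body potential, and no pair interaction. By a renormalization group argument he predicted infinitely many bound states with $\log|E_n|\sim-2\pi^2n^2/27$. Such an effect has been excluded for five or more particles \cite{BBV21}, and a related effect for three fermions was proved in \cite{Gri14}. Our method proves Nishida's prediction, including the constant (Theorem \ref{efimov}). We know of no earlier proof of it, and have not found the three-body interaction in the literature.

Several of our tools are borrowed. Logarithmic behavior at the triple point is familiar from hyperspherical calculations such as \cite{KM06}. Trial functions built from resonances are used for the Efimov effect in \cite{OS79}. The oscillation argument in Theorem \ref{three} goes back to Moser \cite{Mos61}, and essential self-adjointness is deduced from a Hardy inequality as in \cite{NN09}.

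\section{Pair interactions}

\subsection{the Hamiltonian}

We choose the unit of length so that $a=1$ and remove the center of mass. The configuration space is
\begin{equation}
X_N=\Big\{x\in(\bbR^2)^N:\ \sum x_i=0\Big\}\cong\bbR^{2N-2},\qquad \rho=|x|,
\end{equation}
and the free Hamiltonian is the Laplacian $-\De$ of $X_N$. We let $H_N$ act on all of $L^2(X_N)$. It commutes with permutations, and the bosonic operator is its restriction to the symmetric subspace $\cH_N$. Its quadratic form is $\cE_N$, with domain $Q_N$. For any form $\cE$ we put $\cE^\ka(\psi)=\cE(\psi)+\ka^2\|\psi\|^2$. Constants may depend on $N$. We use three known facts.

\medskip
(A) \cite{DFT94}, \cite{DR04}, \cite{GH22}. Let $B$ be restriction to the planes $x_i=x_j$, let $R_0=(-\De+\ka^2)^{-1}$, and let $G=R_0B^*$, so that $\|G\|\le C/\ka$. For large $\ka$ there is a self-adjoint operator $\Phi\ge c\log\ka$ on the planes with
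\begin{equation}
(H_N+\ka^2)^{-1}=R_0+G\Phi^{-1}G^*.
\end{equation}
The space $Q_N$ consists of the functions $\psi=v+G\xi$ with $v\in H^1$ and $\xi$ in the form domain of $\Phi$. The charge $\xi$ does not depend on $\ka$, and $\cE_N^\ka(\psi)=\|\nabla v\|^2+\ka^2\|v\|^2+(\xi,\Phi\xi)$.

Consequently, for large $\ka$, $g\in C_c^\infty$ and $\psi\in Q_N$,
\begin{equation}\label{free}
\|(H_N+\ka^2)^{-1}-R_0\|\le\frac{C}{\ka^2\log\ka},
\end{equation}
\begin{equation}\label{charge}
\cE_N(g,\psi)=(-\De g,\psi)-(Bg,\xi),\qquad \|\xi\|^2\le\frac{C}{\log\ka}\,\cE_N^\ka(\psi).
\end{equation}

(B) \cite{GQT21}, \cite{GH22}. There are bounded potentials $V_\ep$, supported in $|x|\le\ep$, such that for each $N$ the operators $-\De+\sum_{i<j}V_\ep(x_i-x_j)$ are uniformly bounded below and converge to $H_N$ in the resolvent sense as $\ep\to0$.

\medskip
(C) \cite[Appendix F]{AGHH88}. Fix a smooth positive function $\ell$ of $|x_1-x_2|>0$ which equals $\log(1/|x_1-x_2|)$ near zero and is constant near infinity. Then $\ell\vp\in Q_2$ exactly when $\vp$ and $\nabla\vp$ are in $L^2(\ell^2dx)$, and
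\begin{equation}
\cE_2(\ell\vp)=\int\ell^2|\nabla\vp|^2-\ell\,(\De\ell)\,|\vp|^2 .
\end{equation}
Here $\De\ell$ is computed away from the origin.

\subsection{locality}

\begin{defn}
A closed semibounded form $\cE$ on $L^2(\bbR^d)$ is local if its domain is invariant under multiplication by bounded real Lipschitz functions $\chi$, and
\begin{equation}\label{local}
\cE(\chi\psi)\le {\rm Re}\,\cE(\chi^2\psi,\psi)+\|\psi\nabla\chi\|^2 .
\end{equation}
\end{defn}

Schr\"odinger forms and weighted Dirichlet integrals satisfy (\ref{local}) with equality. Sums of local forms in separate variables are local. If $\sum\chi_j^2=1$, then (\ref{local}) gives the localization formula
\begin{equation}\label{ims}
\cE(\psi)\ge\sum_j\cE(\chi_j\psi)-\sum_j\|\psi\nabla\chi_j\|^2 .
\end{equation}
If $\cE^\ka\ge0$ and $|\chi|\le1$, we may add (\ref{local}) for $\chi$ and for $(2-\chi^2)^{1/2}$ to get
\begin{equation}\label{mult}
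\cE^\ka(\chi\psi)\le2\cE^\ka(\psi)+2\|\psi\nabla\chi\|^2 .
\end{equation}

Let $K$ be the operator of a local form, with $K+\ka^2\ge0$. We call $\psi\in L^2$ a \emph{solution} in an open set $O$ if it is orthogonal to $(K+\ka^2)g$ for all $g\in D(K)$ with compact support in $O$.

\begin{lem}\label{speed}{\ }
\begin{enumerate}
\item $K$ does not enlarge supports, and functions with separated supports are orthogonal for $\cE$.
\item There are functions $P_\ep$ of $K$ which map $L^2$ into $D(K)$, enlarge supports by at most $\ep$, and converge strongly to the identity in $L^2$ and in the form domain.
\item If $\psi$ is a solution in $O$, then $P_\ep\psi=\psi$ at distance more than $\ep$ from the complement of $O$.
\end{enumerate}
\end{lem}

\pr Put $L=K+\ka^2$. Taking $\chi=e^F$ in (\ref{local}) and differentiating $\|e^Fe^{-sL}\psi\|^2$ gives $\|e^Fe^{-sL}e^{-F}\|\le\exp(s\|\nabla F\|_\infty^2)$. By Theorem \ref{quoted}.1 in the Appendix, $\cos(s\sqrt L)$ enlarges supports by at most $|s|$. The first part follows because $L$ and its form are the limits of $2s^{-2}(1-\cos s\sqrt L)$.

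Take an even function $h$ with $h(0)=1$ and $\hat h\in C_c^\infty(-1,1)$. Then $P_\ep=h(\ep\sqrt L)$ is an average of the $\cos(s\sqrt L)$ with $|s|\le\ep$, which gives the second part. By the Paley--Wiener theorem the Fourier transform of $h_1(\lambda)=(1-h(\lambda))/\lambda^2$ is also supported in $[-1,1]$. So $h_1(\ep\sqrt L)$ maps $L^2$ into $D(K)$ and enlarges supports by at most $\ep$. The third part follows from $1-P_\ep=\ep^2Lh_1(\ep\sqrt L)$.
\bigskip

Thus a solution lies locally in $D(K)$ and satisfies the equation locally in the form sense. Conversely, any $\psi\in L^2$ which does this is a solution, by the first part and a partition of unity. In particular being a solution is a local property. By (\ref{local}),
\begin{equation}\label{cacc}
\cE^\ka(\chi\psi)\le\|\psi\nabla\chi\|^2
\end{equation}
for $\chi$ with compact support in $O$. Cutting off at infinity extends this to bounded Lipschitz $\chi$ with closed support in $O$.

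Given $x\in X_N$, let $n_1,\dots,n_m$ be the sizes of the groups of particles which coincide at $x$. Then $X_N=X_{n_1}\oplus\dots\oplus X_{n_m}\oplus Y$. With $X_1=\{0\}$ and $H_1=0$ we define
\begin{equation}\label{cluster}
H_x=H_{n_1}+\dots+H_{n_m}-\De_Y .
\end{equation}

\begin{lem}\label{clus}
$\cE_N$ is local. On functions supported in a small ball about $x$, the operators $H_N$ and $H_x$ have the same domain and action, and so do their forms.
\end{lem}

\pr Let $\psi=(H_N+\ka^2)^{-1}f$ with $\ka$ large, and define $\psi_\ep$ in the same way with the operators in (B). Write (\ref{local}) for $\psi_\ep$. Forms are lower semicontinuous under resolvent convergence, so $\chi\psi\in Q_N$ and
\[
\cE_N^\ka(\chi\psi)\le{\rm Re}(\chi^2\psi,f)+\|\psi\nabla\chi\|^2 .
\]
This gives (\ref{local}) and (\ref{mult}) on $D(H_N)$, and hence on $Q_N$.

The approximations to $H_N$ and $H_x$ have the same potential near $x$. Their wave propagators therefore agree for small times on functions supported in a small ball. This passes to the limit, and the wave propagator determines the operator and the form as in Lemma \ref{speed}.
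\bigskip

Where no three particles coincide, Lemma \ref{clus} and (C) show that $\cE_N$ is locally a weighted Dirichlet integral plus a bounded potential. There (\ref{local}) and (\ref{ims}) are equalities.

\subsection{short distances}

The pair interaction becomes weak at short distances, so Hardy inequalities survive.

\begin{lem}\label{hardy}
Let $N\ge3$. Let $w\ge0$ be homogeneous of degree $-2$, bounded on the unit sphere of $X_N$, and such that $w\le-\De$. For each $\eta>0$ there is $r>0$ such that
\begin{equation}
\cE_N(\psi)\ge(1-\eta)\int w|\psi|^2
\end{equation}
for all $\psi\in Q_N$ supported in $\rho<r$.
\end{lem}

\pr The usual Hardy inequality is $(N-2)^2\rho^{-2}\le-\De$. Taking a convex combination, we may assume $w\ge c\rho^{-2}$. Put $w_\ep=w\min(1,\rho^2/\ep^2)$. For a large $M$ choose a radial partition $\sum\chi_j^2=1$ with
\[
\sum|\nabla\chi_j|^2\le CM^{-2}w_\ep .
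\]
We can take one piece in the ball $\rho<\ep e^M$ and the others in shells of logarithmic width $2M$. On a piece of outer radius $s$ we have $cs^{-2}\le w_\ep\le C_Ms^{-2}$.

Let $w'$ be the restriction of $w_\ep$ to this piece, and take $\ka^2=\eta s^{-2}$. By (\ref{free}),
\[
\|w'^{1/2}(H_N+\ka^2)^{-1}w'^{1/2}\|\le1+\frac{C_M}{\eta\log\ka}.
\]
So if $r$ is small, $\cE_N(\chi_j\psi)\ge(1-C\eta)\int w_\ep|\chi_j\psi|^2$. Now use (\ref{ims}) with $M^{-2}\le\eta$, let $\ep\to0$, and rename $\eta$.
\bigskip

One more localization gives, on all of $Q_N$,
\begin{equation}\label{hardy2}
\cE_N(\psi)\ge\tfrac12(N-2)^2\|\psi/\rho\|^2-C\|\psi\|^2 .
\end{equation}

\begin{defn}
For $N\ge3$, $\dot H_N$ is the restriction of $H_N$ to the functions in its domain with compact support in $X_N\setminus\{0\}$.
\end{defn}

By (\ref{hardy2}) and (\ref{mult}), cutoffs of $\psi\in Q_N$ near zero and infinity stay bounded in $Q_N$, so they converge weakly to $\psi$. With Lemma \ref{speed} this shows that $D(\dot H_N)$ is dense in $Q_N$. Thus $H_N$ is the Friedrichs extension of $\dot H_N$. The kernel of $\dot H_N^*+\ka^2$ consists of the square integrable solutions in $X_N\setminus\{0\}$.

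\section{Three particles}

\subsection{positive solutions}

Now $X_3=\bbR^4$. Fix $\ka>0$ with $-\ka^2<\inf{\rm spec}\,H_3$, and put
\begin{equation}
t=\log(1/\rho),\qquad \ell_{ij}=\ell(x_i-x_j),\qquad J=\ell_{12}\ell_{13}\ell_{23},\qquad U=\De J/J .
\end{equation}
Here $U$ is computed off the collision planes. By Lemma \ref{clus} and (C), for $\vp$ vanishing near the origin,
\begin{equation}
\cE_3(J\vp)=\int J^2\big(|\nabla\vp|^2-U|\vp|^2\big).
\end{equation}
So away from the origin $\psi=J\vp$ is a solution when $\vp$ is a weak solution of
\begin{equation}\label{pde}
\nabla\cdot(J^2\nabla\vp)=(\ka^2-U)J^2\vp .
\end{equation}
We use the word in this sense also when $\psi$ is not known to be square integrable.

Near the origin, with $x_{ij}=x_i-x_j$,
\[
U=2\sum_{\rm cyclic}\frac{x_{12}\cdot x_{13}}{|x_{12}|^2|x_{13}|^2\,\ell_{12}\ell_{13}},\qquad \ell_{ij}\ge t-1 .
\]
When $|x_{12}|\ll\rho$ the two singular terms combine to
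\[
\frac{2x_{12}}{|x_{12}|^2\ell_{12}}\cdot\Big(\frac{x_{13}}{|x_{13}|^2\ell_{13}}-\frac{x_{23}}{|x_{23}|^2\ell_{23}}\Big),
\]
and the bracket is $O(|x_{12}|\rho^{-2}t^{-1})$. Hence
\begin{equation}\label{U}
|U|\le C\rho^{-2}t^{-2}
\end{equation}
near the origin. The same cancellation shows that $U$ is bounded away from the origin.

Rescale a shell $|t-T|<3$ to unit size. Near each collision plane the weight $J^2/T^6$ becomes comparable to $(1+T^{-1}\log(1/d))^2$, where $d$ is the distance to the plane. These are $A_2$ weights uniformly in $T$, and they tend to $1$ in every $L^q$, $q<\infty$. So the local boundedness, Harnack and H\"older estimates of Theorem \ref{quoted}.2 hold for (\ref{pde}), uniformly on such shells.

\begin{lem}\label{asymp}
Let $J\vp$ be a positive solution in a punctured ball about the origin. Then as $\rho\to0$, either $\rho^2t^6\vp$ tends to a positive constant, or $\vp=O(\rho^{-1/2})$.
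\end{lem}

\pr Define integrals over the unit sphere by
\[
n(t)=\rho^2\int J^2\vp\,d\omega,\qquad F(t)=\rho^2\int J^2\partial_t\vp\,d\omega .
\]
We have $\int J^2d\omega\sim2\pi^2t^6$, so Harnack's inequality makes $\vp$ comparable to $\rho^{-2}t^{-6}n(t)$. Also
\[
\partial_t\log J=\sum_{i<j}\frac1{\ell_{ij}}=\frac3t+O\Big(t^{-2}\sum_{i<j}\big|\log(\rho/|x_{ij}|)\big|\Big).
\]
Test (\ref{pde}) against radial functions and use (\ref{U}). The result is
\begin{equation}
F'=O(t^{-2})\,n,\qquad n'=F-\big(2-6/t+O(t^{-2})\big)n .
\end{equation}
For $t\ge t_0$, with $t_0$ large, the second equation gives
\begin{equation}\label{duh}
n(t)\le e^{-\frac74(t-t_0)}n(t_0)+\int_{t_0}^te^{-\frac74(t-s)}|F(s)|\,ds .
\end{equation}
The first gives $|F(t)|\le|F(t_0)|+Ct_0^{-1}\sup_{[t_0,t]}n$. Hence $n$ and $F$ are bounded, $F$ has a limit $F_\infty$, and $n\to F_\infty/2$.

Suppose $F_\infty>0$. The functions $T^6e^{-2T}\vp(e^{-T}x)$ are locally equicontinuous on $\bbR^4\setminus\{0\}$. Any limit as $T\to\infty$ is harmonic and comparable to $|x|^{-2}$, so it equals $c|x|^{-2}$. The limit of $n$ fixes $c=F_\infty/4\pi^2$. This is the first alternative.

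Suppose $F_\infty=0$, and put $M_j=\sup_{t\ge t_0}n(t)e^{\frac32\min(t,j)}<\infty$. Integrating $F'$ from infinity gives $|F(s)|\le Ct_0^{-1}M_je^{-\frac32\min(s,j)}$. By (\ref{duh}), $M_j\le C_{t_0}+Ct_0^{-1}M_j$. For $t_0$ large this bounds $M_j$ uniformly in $j$. So $n=O(e^{-3t/2})$, which is the second alternative.

\subsection{three-body interactions}

\begin{thm}\label{three}{\ }
\begin{enumerate}
\item The kernel of $\dot H_3^*+\ka^2$ is spanned by a positive symmetric function $\phi$ with
\begin{equation}\label{phi}
\phi=J\rho^{-2}t^{-6}(1+o(1))\qquad(\rho\to0).
\end{equation}
Thus $\dot H_3$ has deficiency indices $(1,1)$, both on $L^2(X_3)$ and on $\cH_3$.
\item The self-adjoint extensions other than $H_3$ form a family $H_{3,\beta}$, $\beta\in\bbR$. The form domain of $H_{3,\beta}$ consists of the functions $\phi f=v+f(0)\phi$ with $v\in Q_3$ and $f(0)\in\bbC$, and
\begin{equation}\label{beta}
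\cE^\ka_{3,\beta}(\phi f)=\int\phi^2|\nabla f|^2+\beta|f(0)|^2 .
\end{equation}
These forms are semibounded and local, with equality in (\ref{local}).
\item Every number below the spectrum of $H_3$ is the ground state energy of one of these extensions.
\end{enumerate}
\end{thm}

\pr
\begin{enumerate}
\item We first note a maximum principle. A real solution of finite energy in $\rho>r$ which is nonpositive on $\rho=r$ is nonpositive throughout. Indeed its positive part is an admissible test function, and $\cE_3^\ka$ is coercive.

For existence, solve (\ref{pde}) in $\rho>1/j$ with $\vp=1$ on the boundary, by the Lax--Milgram theorem. The solution is positive. Normalize it at a fixed point. By Harnack's inequality a subsequence converges as $j\to\infty$ to a positive solution $\phi$ in $X_3\setminus\{0\}$. By (\ref{cacc}), $\phi$ is square integrable at infinity.

If the second alternative of Lemma \ref{asymp} held, then $\phi/\rho\in L^2$. Take $\chi$ in (\ref{cacc}) vanishing for $\rho<\ep$ and equal to $1$ for $\rho>2\ep$. Letting $\ep\to0$ gives $\phi=0$, a contradiction. So (\ref{phi}) holds after normalization. In particular
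\begin{equation}\label{mass}
\int_{\rho<e^{-T}}\phi^2\ \sim\ 2\pi^2\int_T^\infty t^{-6}dt=\frac{2\pi^2}{5}\,T^{-5},
\end{equation}
and $\phi\in L^2$.

For uniqueness, let $\psi$ be a real square integrable solution and put $f=\psi/\phi$. Local boundedness gives $|\psi|/J\le C\rho^{-2}t^{-3}$, so $|f|\le Ct^3$ near the origin. Let $m_+(t)$ and $m_-(t)$ be the maximum and minimum of $f$ on the sphere $\rho=e^{-t}$. By the maximum principle $m_-(t)\le f\le m_+(t)$ outside this sphere.

Apply Harnack's inequality on the sphere $\rho=e^{-t}$ to the nonnegative solutions $m_+(t+3)\phi-\psi$ and $\psi-m_-(t+3)\phi$, and add the results. For large $t$ this gives
\[
m_+(t)-m_-(t)\le\theta\,\big(m_+(t+3)-m_-(t+3)\big)
\]
with a fixed $\theta<1$. The oscillation grows at most like $t^3$, so it vanishes and $f$ is constant. Uniqueness also shows that $\phi$ is symmetric.

\item By Theorem \ref{quoted}.3 the extensions have the forms $\cE_3^\ka(v)+\beta|f(0)|^2$. For bounded $f$ with compact support away from the origin, testing the equation for $\phi$ with $|f|^2\phi$ gives $\cE_3^\ka(\phi f)=\int\phi^2|\nabla f|^2$. Such functions $\phi f$ are dense in $Q_3$, so (\ref{beta}) follows.

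If $\chi$ is bounded and Lipschitz, then $(\chi-\chi(0))\phi\in Q_3$. Indeed the cost of cutting it off at $\rho=\ep$ is at most $C\int_{\rho<2\ep}\phi^2\to0$. Hence $(\chi f)(0)=\chi(0)f(0)$, and locality can be read off from (\ref{beta}).

\item For $\beta=0$ the form (\ref{beta}) is nonnegative and vanishes on $\phi$. So the ground state energy is $-\ka^2$, and this was an arbitrary number below the spectrum of $H_3$.
\end{enumerate}

\res
\begin{enumerate}
\item The operators $H_{3,\beta}$ come from a renormalized three-body force, just as $H_2$ comes from a two-body force. By Lemma \ref{speed}, $g_\ep=(H_3+\ka^2)P_\ep\phi$ is supported in $\rho\le\ep$. For $\beta>0$ put $c_\ep^{-1}=(g_\ep,P_\ep\phi)+\beta$. The resolvent of $H_3-c_\ep\,g_\ep(g_\ep,\cdot)$ at $-\ka^2$ is
\[
(H_3+\ka^2)^{-1}+\beta^{-1}P_\ep\phi\,(P_\ep\phi,\cdot).
\]
This converges in norm to the resolvent of $H_{3,\beta}$. Any given extension has $\beta>0$ once $\ka$ is chosen large enough.

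\item There is no conflict with the self-adjointness of $H_3$. The charge of $\phi$ is of size $\rho^{-2}t^{-4}$. It is not square integrable, so it lies outside the space on which $\Phi$ acts.
\end{enumerate}

\section{Four particles}

\subsection{the form}

Fix an extension $H_{3,\beta}$. For $k=1,\dots,4$ let $z_k\in X_3$ be the internal coordinate of the triple which omits particle $k$. Let $y_k\in\bbR^2$ be $\sqrt{3/4}$ times the position of particle $k$ relative to the center of that triple. Then $(z_k,y_k)$ are orthogonal coordinates on $X_4=\bbR^6$. The cones $C_k=\{|z_k|<\rho/10\}$ are disjoint, and in $C_k$ particle $k$ meets no other particle.

We define a form $\cF$ on functions with compact support in $X_4\setminus\{0\}$. Away from the planes $z_k=0$ it is $\cE_4$. In $C_k$ it is the form of $H_{3,\beta}-\De_{y_k}$. That is, for $u=\phi(z_k)f_k$ supported in $C_k$,
\begin{equation}\label{cone}
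\cF(u)=\int\phi^2|\nabla f_k|^2\,dz\,dy+\beta\int|f_k(0,y)|^2dy-\ka^2\|u\|^2 .
\end{equation}
By Lemma \ref{clus} the two prescriptions agree where both apply, and both satisfy (\ref{ims}) with equality. We define $\cF$ in general by that equality, and the result does not depend on the partition. On functions supported in $\rho>\ep$ it is closable and bounded below. All these forms are real, so we work with real functions.

The attraction will come from the function
\begin{equation}
\Psi_0=\sum_{k=1}^4|z_k|^{-2},
\end{equation}
which is harmonic off the four planes. Put $h_k=\Psi_0-|z_k|^{-2}$. On the plane $z_k=0$ one has $|z_l|^2=\frac89|y_k|^2$ for $l\ne k$, so
\begin{equation}\label{27}
h_k(0,y)=\frac{27}{8|y|^2}.
\end{equation}

\subsection{shells}

Fix $A>0$. We study $\cF$ on symmetric functions supported in the shell
\begin{equation}
W=\{T<t<T+A\sqrt T\},\qquad t=\log(1/\rho),
\end{equation}
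as $T\to\infty$. Let $\rho_-<\rho_+$ be its radii. Put $r_0=\rho_-e^{-\sqrt T}$ and $D=\{z\in X_3:|z|<r_0\}$. In this subsection we multiply $\phi$ by $T^3$, which replaces $\beta$ by $T^6\beta$ in (\ref{cone}). Define
\begin{equation}
Z=\int_D\phi^2,\qquad \bar f=Z^{-1}\int_Df\phi^2\,dz,\qquad \phi_0=|z|^{-2}.
\end{equation}

\begin{lem}\label{weight}
With $p=5$ the following hold, uniformly for $r_0\le r\le\rho_+$.
\begin{enumerate}
\item $Z\sim2\pi^2T/p$, and $\int_{r_0<|z|<\rho_+}\phi^2=O(\sqrt T)$.
\item On the sphere $|z|=r$ we have $\phi\ge c\phi_0$, and the mean square of $\phi/\phi_0-1$ tends to zero.
\item For $\phi f$ in the three-body form domain,
\begin{equation}\label{poinc}
\int_{|z|<r}\phi^2\frac{|f-\bar f|^2}{(|z|+r_0)^2}\le C\int_{|z|<r}\phi^2|\nabla f|^2 .
\end{equation}
\end{enumerate}
\end{lem}

\pr The first two parts follow from (\ref{phi}) and (\ref{mass}). Along each ray $\phi^2$ is comparable to $|z|^{-4}m$, where $m$ is a constant multiple of $J^2(\log|z|)^{-12}$. The logarithmic derivative of $m$ with respect to $\log|z|$ is $O(1/T)$. If $g$ vanishes near zero, integrating $g^2\,\partial_s(ms^{-2})$ by parts gives
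\[
\int_0^rg^2ms^{-3}ds\le C\int_0^r(g')^2ms^{-1}ds .
\]
By density we obtain
\begin{equation}\label{ray}
\int_{|z|<r}\phi^2|f-f(0)|^2|z|^{-2}\le C\int_{|z|<r}\phi^2|\nabla f|^2 .
\end{equation}
Thus $Zr_0^{-2}|\bar f-f(0)|^2$ is also bounded by the right side. Since $\int_{|z|<r}\phi^2(|z|+r_0)^{-2}\le CZr_0^{-2}$, we get (\ref{poinc}).
\bigskip

For symmetric $u$ the four functions $\bar f_k(y)$ are the same, and we call them $\bar f$. Let $\eta_u(s)$ be the average of $\bar f$ over the circle $\log(1/|y|)=T+s\sqrt T$. It is supported in $[0,A+o(1)]$. This is the variable that survives the limit.

Given a small $\si$, choose a partition $\chi_0^2+\dots+\chi_4^2=1$ as follows. For $k\ge1$, $\chi_k$ is a function of $|z_k|/\rho$ which equals $1$ below $\si^2$ and $0$ above $\si$. We let it vary logarithmically, so that
\begin{equation}\label{logcut}
\sum_j|\nabla\chi_j|^2\le C(\log\si)^{-2}|z_k|^{-2}
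\end{equation}
on the layer $\si^2<|z_k|/\rho<\si$. Define
\begin{equation}
\tn{u}^2=\sum_{k=1}^4\int\phi^2|\nabla(\chi_kf_k)|^2+\cE_4(\chi_0u)+\sqrt T\|\eta_u\|^2 .
\end{equation}

\begin{lem}\label{garding}
We can fix $\si$ so that, for large $T$ and all symmetric $u$ supported in $W$,
\begin{gather}
\tn{u}^2\le C\cF(u)+C'\sqrt T\|\eta_u\|^2,\label{g1}\\
\sqrt T\|\eta_u'\|^2+\int|\bar f|^2|y|^{-2}dy\le C\tn{u}^2,\label{g2}\\
\|u/\rho\|=(8\pi Z\sqrt T)^{1/2}\|\eta_u\|\,(1+o(1))+O(\tn{u}).\label{g3}
\end{gather}
Moreover the $L^2$ norm of $u/\rho$ on the set where all $|z_k|\ge\de\rho$ is at most $C_\de\tn{u}$.
\end{lem}

\pr Write $I=\sum_k\int\phi^2|\nabla(\chi_kf_k)|^2$. Since $\chi_k=1$ where the average over $D$ is taken, Jensen's inequality gives $\int|\nabla\bar f|^2dy\le I/Z$. Let $\bar f^\perp$ be the nonradial part of $\bar f$. Then
\begin{equation}\label{perp}
\int|\bar f^\perp|^2|y|^{-2}\le I/Z,\qquad \int|\bar f|^2|y|^{-2}\le2\pi\sqrt T\|\eta_u\|^2+I/Z .
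\end{equation}
Also $2\pi T^{-1/2}\|\eta_u'\|^2\le I/Z$. As $Z$ is of order $T$, this proves (\ref{g2}).

Apply Lemma \ref{hardy} with $w=\frac14\sum_k\min(|z_k|^{-2},\si^{-4}\rho^{-2})$. This is allowed because $|z|^{-2}\le-\De$ on $\bbR^4$. For large $T$ it gives
\begin{equation}\label{outer}
\sum_k\|\chi_0u/|z_k|\|^2\le8\,\cE_4(\chi_0u).
\end{equation}
In particular $\tn{u}^2$ is a sum of nonnegative terms.

In the cone $|z_k|<\si\rho$ split $\chi_kf_k$ into the radial part of $\bar f$, the function $\bar f^\perp$, and $\chi_kf_k-\bar f$. By (\ref{perp}) and (\ref{poinc}), the last two contribute $O(I^{1/2})$ to $\|\chi_ku/\rho\|$. By Lemma \ref{weight}.1 the first contributes $(2\pi Z\sqrt T)^{1/2}\|\eta_u\|(1+o(1))$. Together with (\ref{outer}) this gives (\ref{g3}).

If we omit the region $|z_k|<\de\rho$, the integral of $\phi^2$ over each slice of fixed $y$ is at most $C_\de$. This gives the last assertion. These estimates and (\ref{ray}) also show that the last two terms of (\ref{cone}), for $\chi_ku$, are $O(T^6e^{-2T})\tn{u}^2$. They are negligible here and below.

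Finally we use (\ref{ims}), which is an equality for $\cF$. On the $k$th layer $u^2=(\chi_ku)^2+(\chi_0u)^2$. By (\ref{logcut}), (\ref{poinc}) and (\ref{outer}) the localization error is at most
\[
C(\log\si)^{-2}\big(I+\cE_4(\chi_0u)\big)+C_\si\int|\bar f|^2|y|^{-2},
\]
where $C$ does not depend on $\si$. Fix $\si$ so that the first coefficient is less than $1/2$. Then (\ref{perp}) gives (\ref{g1}).
\bigskip

Next we construct approximate eigenfunctions. Let $\eta\in C_c^\infty(0,A)$, and let $\zeta=\eta((t-T)/\sqrt T)$, regarded as a function on $X_4$. Let $\theta$ be smooth, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $2\de<\si^2$ put $\theta_k=\theta(|z_k|/\de\rho)$ and
\begin{equation}
\Psi=\sum_k\theta_k\,\zeta\,\phi(z_k)+g,\qquad g=\Big(1-\sum_k\theta_k\Big)\zeta\,\Psi_0 .
\end{equation}
This function is symmetric. It lies in the form domain, since $g$ is smooth and vanishes near the planes $z_k=0$. Near these planes $f_k=\zeta$, so $\eta_\Psi\to\eta$ in $H^1$. Define
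\begin{equation}
q(\eta_1,\eta_2)=\int\eta_1'\eta_2'-\ga\,\eta_1\eta_2,\qquad \ga=\frac{27p}{4}.
\end{equation}

\begin{lem}\label{quasi}
For symmetric $u$ supported in $W$,
\begin{equation}
\cF(\Psi,u)=8\pi ZT^{-1/2}q(\eta,\eta_u)+\big(O(\de)+o(1)\big)T^{1/4}\tn{u}.
\end{equation}
The errors are uniform in $u$, and $o(1)$ refers to $T\to\infty$ with $\de$ and $\eta$ fixed.
\end{lem}

\pr We write $\simeq$ for equality up to $o(1)T^{1/4}\tn{u}$. We use repeatedly that $\int_W\rho^{-6}=O(\sqrt T)$ and that $|\nabla^j\zeta|\le CT^{-1/2}\rho^{-j}$ for $j=1,2$. On the support of $\theta_k$ we have $\chi_k=1$. Dropping the index $k$,
\begin{equation}\label{split}
\cF(\theta\zeta\phi,u)\simeq\int\phi^2\theta\,\nabla\zeta\cdot\nabla f+\int\phi^2\zeta\,\nabla\theta\cdot\nabla f .
\end{equation}

In the first integral the region $z\notin D$ contributes $O(1)\tn{u}$, by Lemma \ref{weight}.1 and the Schwarz inequality. For $z\in D$ we may replace $\nabla\zeta$ by its value at $z=0$, with an exponentially small error. So the first integral is
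\begin{equation}\label{kin}
\simeq Z\int\nabla_y\zeta(0,y)\cdot\nabla\bar f\,dy=2\pi ZT^{-1/2}\int\eta'\eta_u' .
\end{equation}

The second integral lives on the layer $\de<|z|/\rho<2\de$. By Lemma \ref{weight}.2, $|\phi^2-\phi_0^2|/\phi\le C|\phi-\phi_0|$ there, so we may replace $\phi$ by $\phi_0$. Integrate by parts and discard the term with $\nabla\zeta$. Since $\phi_0$ is harmonic, the result is
\begin{equation}\label{lay1}
\simeq-\int\zeta\,\De(\theta\phi_0)\,\phi_0f .
\end{equation}

Now consider $\cF(g,u)$. It equals $\cE_4(g,\tilde\chi u)$, where $\tilde\chi$ is homogeneous of degree zero, equals $1$ near the support of $g$, and vanishes near the planes $z_k=0$. By (\ref{mult}) and Lemma \ref{garding},
\[
\cE_4(\tilde\chi u)+\|\tilde\chi u/\rho\|^2\le C_\de\tn{u}^2 .
\]
Apply (\ref{charge}) with $1/\rho_+=e^T$ in place of $\ka$. The charge of $\tilde\chi u$ has norm at most $C_\de T^{-1/2}\tn{u}$, while $\|Bg\|\le C_\de T^{1/4}$. Hence $\cF(g,u)\simeq(-\De g,u)$.

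Again we discard the derivatives of $\zeta$. What remains is supported in the four layers, because $\Psi_0$ is harmonic. There $u=\phi f$, and we replace $\phi$ by $\phi_0$. Each layer contributes
\begin{equation}\label{lay2}
\simeq-\int\zeta\,\De\big((1-\theta)\Psi_0\big)\,\phi_0f .
\end{equation}

We have $\theta\phi_0+(1-\theta)\Psi_0=\Psi_0-\theta h$. So the sum of (\ref{lay1}) and (\ref{lay2}) is $\int\zeta\,\De(\theta h)\,\phi_0f$. The function $\De(\theta h)$ is supported in the layer and bounded by $C\de^{-2}\rho^{-4}$. It follows that $\|\zeta\,|z|\,\De(\theta h)\|\le C\de T^{1/4}$. By (\ref{poinc}) we may replace $f$ by $\bar f$, with error $O(\de)T^{1/4}\tn{u}$. We may also replace $\zeta$ by its value at $z=0$.

The integral over $z$ is now explicit. On $\bbR^4$ we have $\De_z\phi_0=-4\pi^2\de_0$, and $\De_y(\theta h)=O(\rho^{-4})$. By (\ref{27}),
\[
\int\De(\theta h)\,\phi_0\,dz=-4\pi^2h(0,y)+O(\de^2)|y|^{-2}=\Big(-\frac{27\pi^2}{2}+O(\de^2)\Big)|y|^{-2}.
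\]
So, up to the stated errors, each layer contributes $-2\pi\cdot\frac{27\pi^2}{2}\sqrt T\int\eta\,\eta_u$. Add (\ref{kin}), sum over the four values of $k$, and use $27\pi^2T/2Z\to\ga$. This proves the lemma.
\bigskip

\begin{lem}\label{levels}
Let $\lambda_n(T)$ be the $n$th min-max value of $T\cF(u)/\|u/\rho\|^2$ over symmetric $u$ supported in $W$. Then
\begin{equation}
\lim_{T\to\infty}\lambda_n(T)=(\pi n/A)^2-\ga .
\end{equation}
\end{lem}

\pr The numbers on the right are the eigenvalues of $q$ on $H_0^1(0,A)$. Take $u=\Psi$ in Lemma \ref{quasi} and use (\ref{g1}). This gives $\tn{\Psi}\le CT^{1/4}$, with $C$ independent of $\de$ once $T$ is large. With (\ref{g3}), the quotient for $\Psi$ is $q(\eta,\eta)/\|\eta\|^2+O(\de)+o(1)$. Letting $\eta$ range over an $n$-dimensional space gives the upper bound.

For the lower bound take functions $u=u_T$ such that $\eta_u$ is orthogonal to the first $n-1$ eigenfunctions of $q$. Normalize them by $\|u/\rho\|^2=8\pi Z\sqrt T$. We may assume that the quotient is bounded above, so that $\cF(u)\le C\sqrt T$. Then (\ref{g1}) and (\ref{g3}) give $\tn{u}=O(T^{1/4})$ and $\|\eta_u\|\to1$. By (\ref{g2}) a subsequence of $\eta_u$ converges, weakly in $H^1$ and strongly in $L^2$. The limit $\eta_*\in H_0^1(0,A)$ is a unit vector with the same orthogonality.

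For any $\eta\in C_c^\infty(0,A)$ write
\[
\cF(u)=2\cF(\Psi,u)-\cF(\Psi)+\cF(u-\Psi).
\]
By (\ref{g1}) the last term is at least $-C\sqrt T\|\eta_u-\eta_\Psi\|^2$. So by Lemma \ref{quasi} the lower limit of the quotient along the subsequence is at least
\[
2q(\eta,\eta_*)-q(\eta,\eta)-C\|\eta_*-\eta\|^2-O(\de).
\]
Let $\de\to0$ and then $\eta\to\eta_*$ in $H^1$. We obtain $q(\eta_*,\eta_*)\ge(\pi n/A)^2-\ga$.

\subsection{collapse}

Let $K^\ep$ be the operator on symmetric functions in $\rho>\ep$ defined by the closure of $\cF$. It is the four-body Hamiltonian with the three-body interaction $\beta$ and a hard core at the quadruple collision.

\begin{thm}\label{four}
Let $\beta\in\bbR$.
\begin{enumerate}
\item $\cF$ is not bounded below on symmetric functions.
\item For $0<\alpha<1$ the spectrum of $K^\ep$ below $-\ep^{-2\alpha}$ is finite when $\ep$ is small. The number of eigenvalues there is
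\begin{equation}
\frac1\pi\sqrt{135\log(1/\ep)}\ \big(1-\sqrt\alpha+o(1)\big)\qquad(\ep\to0).
\end{equation}
\end{enumerate}
\end{thm}

\pr Here $\ga=135/4$. Take $A$ large. By Lemma \ref{levels}, for large $T$ each shell carries a space of dimension at least $A\sqrt\ga/\pi-2$ on which
\begin{equation}\label{neg}
\cF(u)\le-cT^{-1}\|u/\rho\|^2\le-cT^{-1}e^{2T}\|u\|^2 .
\end{equation}
This proves the first part.

Put $L=\log(1/\ep)$ and $E=\ep^{-2\alpha}$. In the variable $2\sqrt t$ a shell has width $A+o(1)$. The range $\alpha L+\log L<t<L$ therefore holds $2\sqrt L\,(1-\sqrt\alpha+o(1))/A$ disjoint shells. In each of them (\ref{neg}) gives $\cF(u)<-E\|u\|^2$. Functions in different shells are orthogonal for the norm and for the form. Letting $A\to\infty$ after $\ep\to0$, the number of eigenvalues is at least
\begin{equation}\label{count}
\frac{2\sqrt{\ga L}}{\pi}\,\big(1-\sqrt\alpha+o(1)\big).
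\end{equation}

For the upper bound use (\ref{ims}) with a radial partition. One piece covers $t\le t_0$. The others lie in shells which overlap by about $\sqrt A$ in the variable $2\sqrt t$. On the shells the localization error is at most $CA^{-1}t^{-1}\rho^{-2}$. There are three kinds of pieces.
\begin{enumerate}
\item[(a)] On the first piece the form, with its error, is bounded below independently of $\ep$. It contributes nothing once $E$ is large.
\item[(b)] Shells on which $E\rho^2\ge1$ contribute nothing. Indeed $\lambda_1(T)\ge-\ga-1$, provided $t_0$ is large.
\item[(c)] Each remaining shell meets $\alpha L<t<L$. By Lemma \ref{levels} it contributes at most $A\pi^{-1}(\ga+C/A)^{1/2}+1$ negative directions.
\end{enumerate}
The number of shells in (c) is $2\sqrt L\,(1-\sqrt\alpha+o(1))/(A-O(\sqrt A))$. So (\ref{count}) is also an upper bound.
\bigskip

\res
\begin{enumerate}
\item The density of levels does not depend on $\beta$ or on the scattering length. In $135=27\cdot5$, the factor $27$ comes from the geometry in (\ref{27}). The factor $5$ comes from the three pair logarithms, through (\ref{mass}).
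\item The count is for the cutoff operator. We do not analyze the individual self-adjoint realizations without cutoff, beyond showing in Theorem \ref{unique} that all of them are unbounded below.
\end{enumerate}

\subsection{regular potentials}

The same argument works at long distances. Let $V$ be a bounded, real, symmetric function on $X_3$ with compact support. We call it \emph{resonant} if $(-\De+V)\phi=0$ has a positive solution with $|z|^2\phi(z)\to1$ at infinity. Then $-\De+V\ge0$. An example is a spherical well in $\bbR^4$ at the critical depth for binding.

\begin{thm}\label{efimov}
Let $V$ be resonant. The negative spectrum of $-\De+\sum_{k=1}^4V(z_k)$ on $\cH_4$ consists of infinitely many eigenvalues $E_1\le E_2\le\cdots$ of finite multiplicity, and
\begin{equation}
\lim_{n\to\infty}\frac{\log|E_n|}{n^2}=-\frac{2\pi^2}{27}.
\end{equation}
\end{thm}

\pr Averaging over permutations, we may take $\phi$ symmetric. Let $\cF$ be the form of the operator. Define $W$ and $\eta_u$ with $\log\rho$ and $\log|y|$ in place of $\log(1/\rho)$ and $\log(1/|y|)$. Keep $r_0=\rho_-e^{-\sqrt T}$, and do not rescale $\phi$. For large $T$, (\ref{cone}) holds in $W$ with $\beta=\ka=0$. Away from the planes $z_k=0$, $\cF$ is the free Dirichlet integral, which takes the place of $\cE_4$.

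Lemma \ref{weight} now holds with $p=1$. Its first two parts follow from $|z|^2\phi\to1$. For the third, note that $\phi$ is comparable to $(1+|z|)^{-2}$. Use the inequality along rays for $|z|>1$, and the Poincar\'e and trace inequalities on the unit ball. This gives (\ref{ray}) with $1+|z|$ in place of $|z|$, and with the mean of $f$ over the unit ball in place of $f(0)$. Then (\ref{poinc}) follows as before.

Lemmas \ref{garding}, \ref{quasi} and \ref{levels} hold with the same proofs. The ordinary Hardy inequality replaces Lemma \ref{hardy}, and there are no charges. Now $\ga=27/4$.

Count the spectrum below $-E$ as in Theorem \ref{four}, with $E\to0$ and $L=\frac12\log(1/E)$. Shells in $t_0<t<L-\log L$ give the lower bound. Shells in $t>L$ contribute nothing to the upper bound. The first piece of the partition is now a ball, and it contributes a bounded number. So the count is finite for each $E>0$ and equals $\pi^{-1}\sqrt{27L}\,(1+o(1))$. Inverting this relation proves the theorem.

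\section{Many particles}

We can now say what a zero-range theory is without prescribing a construction. We require only that groups of particles do not interact while they are apart. Let $S$ denote symmetrization.

\begin{defn}
A zero-range system with scattering length $1$ is a sequence of self-adjoint operators $K_N$ on $\cH_N$, $N\ge2$, with $K_2=H_2$ and the following property. For $N\ge3$ and $x\in X_N\setminus\{0\}$, define $K_x$ by (\ref{cluster}) with $K_n$ in place of $H_n$. It acts on functions symmetric in each group. Then there is a ball about $x$ such that every $g\in D(K_x)$ supported in the ball satisfies
\begin{equation}\label{system}
Sg\in D(K_N),\qquad K_NSg=SK_xg .
\end{equation}
\end{defn}

No lower bound is assumed, and no condition is imposed where all $N$ particles meet. By Lemma \ref{clus} the operators $H_N$ form such a system.

\begin{thm}\label{unique}{\ }
\begin{enumerate}
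\item $\dot H_N$ is essentially self-adjoint for every $N\ge4$.
\item For any zero-range system, either $K_N=H_N$ for all $N$, or $K_3=H_{3,\beta}$ for some $\beta$ and $K_4$ is unbounded below.
\end{enumerate}
In particular $(H_N)$ is the only zero-range system whose Hamiltonians are bounded below.
\end{thm}

\pr
\begin{enumerate}
\item By (\ref{hardy2}) we can choose $\ka$ so that $\cE_N^\ka(g)\ge\|g/\rho\|^2+\|g\|^2$. Let $\psi$ be in the kernel of $\dot H_N^*+\ka^2$. Take $\chi=\min(\rho,1)$ for $\rho>2\ep$ and $\chi=0$ for $\rho<\ep$, interpolating linearly. Then $|\nabla\chi|\le\chi/\rho$ for $\rho>2\ep$, and $|\nabla\chi|\le2$ everywhere. By (\ref{cacc}),
\[
\|\chi\psi/\rho\|^2+\|\chi\psi\|^2\le\|\chi\psi/\rho\|^2+4\int_{\rho<2\ep}|\psi|^2 .
\]
Letting $\ep\to0$ gives $\psi=0$. Since $\dot H_N+\ka^2\ge1$, this proves essential self-adjointness.

\item Suppose $K_n=H_n$ for all $n<N$. Shrink the balls so that Lemma \ref{clus} applies and they avoid the origin. Then $K_N$ agrees with $\dot H_N$ on the span of the functions $Sg$ in (\ref{system}).

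A symmetric vector orthogonal to the image of this span under $H_N+\ka^2$ is a solution near each $x\ne0$. It therefore lies in the kernel of $\dot H_N^*+\ka^2$. So the span is a core for $\dot H_N$ in $\cH_N$, and $K_N$ extends $\dot H_N$.

For $N=3$, Theorem \ref{three} now shows that $K_3$ is $H_3$ or some $H_{3,\beta}$. If $K_3=H_3$, the first part and induction give $K_N=H_N$ for all $N$.

Suppose $K_3=H_{3,\beta}$. The operators $K_x$ for $N=4$ have local forms, and each agrees with $\cF$ near $x$. Let $u$ be a symmetric function in the domain of $\cF$. By a partition of unity, $u=\sum_jSu_j$ is a finite sum in which $u_j$ has compact support in the ball about a point $x_j$ and is symmetric in each group.

Put $v_j=P_\ep u_j$, using Lemma \ref{speed} for $K_{x_j}$. For small $\ep$ the function $v=\sum_jSv_j$ is in $D(K_4)$. By (\ref{system}) and locality,
\[
(v,K_4v)=\sum_j(v,K_{x_j}v_j)=\cF(v).
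\]
As $\ep\to0$ we have $\cF(v)\to\cF(u)$ and $\|v\|\to\|u\|$. Theorem \ref{four} then shows that $K_4$ is unbounded below.
\end{enumerate}

\res
\begin{enumerate}
\item The hypothesis $K_2=H_2$ only names the scattering length. Every self-adjoint extension of the two-body Laplacian from the complement of the origin is either free or equal to $H_2$ for some $a$ \cite{AGHH88}.
\item The collapse uses Bose symmetry, which makes the exchange term in Lemma \ref{quasi} attractive. For fermions with three internal states the sign should be reversed. We leave open whether the three-body interaction then gives a stable theory for all $N$.
\end{enumerate}

\appendix

\section{Quoted theorems}

Besides (A), (B) and (C) we use the following results.

\begin{thm}\label{quoted}{\ }
\begin{enumerate}
\item {\rm\cite{CS08}} Let $L\ge0$ be self-adjoint on $L^2(\bbR^d)$. Suppose
\[
|(f,e^{-sL}g)|\le e^{-r^2/4s}\|f\|\|g\|
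\]
for all $s>0$ whenever the supports of $f$ and $g$ are at distance $r$. Then $\cos(s\sqrt L)$ enlarges supports by at most $|s|$. The hypothesis follows, on optimizing over $F$, from $\|e^Fe^{-sL}e^{-F}\|\le\exp(s\|\nabla F\|_\infty^2)$ for bounded Lipschitz $F$.

\item {\rm\cite{FKS82}, \cite{Gut89}} Let $w$ be a Muckenhoupt $A_2$ weight on a ball, and let $b$ be bounded. On a smaller concentric ball, weak solutions of $\nabla\cdot(w\nabla\vp)=bw\vp$ have supremum and H\"older norms bounded by their weighted mean square norm on the larger ball. Nonnegative solutions satisfy $\sup\vp\le C\inf\vp$ there. The constants depend only on the two balls, $\|b\|_\infty$, and the $A_2$ constant.

\item {\rm\cite{AS80}} Let $\dot L\ge c>0$ be densely defined and symmetric. Let $\cE$ be the form of its Friedrichs extension, with domain $Q$, and suppose $\ker\dot L^*=\bbC\phi$ with $\phi\ne0$. Then $\dot L$ has deficiency indices $(1,1)$. Its other self-adjoint extensions are the operators of the closed semibounded forms
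\[
v+z\phi\ \mapsto\ \cE(v)+\beta|z|^2\qquad(v\in Q,\ z\in\bbC),
\]
one for each $\beta\in\bbR$.
\end{enumerate}
\end{thm}

\begin{thebibliography}{99}

\bibitem{AGHH88} S. Albeverio, F. Gesztesy, R. H{\o}egh-Krohn, H. Holden, \emph{Solvable Models in Quantum Mechanics}, Springer, 1988.

\bibitem{AS80} A. Alonso, B. Simon, The Birman--Krein--Vishik theory of self-adjoint extensions of semibounded operators, J. Operator Theory 4 (1980), 251--270.

\bibitem{BBV21} S. Barth, A. Bitter, S. Vugalter, The absence of the Efimov effect in systems of one- and two-dimensional particles, J. Math. Phys. 62 (2021), 123502.

\bibitem{BT79} L.W. Bruch, J.A. Tjon, Binding of three identical bosons in two dimensions, Phys. Rev. A 19 (1979), 425--432.

\bibitem{CS08} T. Coulhon, A. Sikora, Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem, Proc. London Math. Soc. 96 (2008), 507--544.

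\bibitem{DFT94} G.F. Dell'Antonio, R. Figari, A. Teta, Hamiltonians for systems of $N$ particles interacting through point interactions, Ann. Inst. H. Poincar\'e 60 (1994), 253--290.

\bibitem{DR04} J. Dimock, S.G. Rajeev, Multi-particle Schr\"odinger operators with point interactions in the plane, J. Phys. A 37 (2004), 9157.

\bibitem{FKS82} E. Fabes, C. Kenig, R. Serapioni, The local regularity of solutions of degenerate elliptic equations, Comm. Partial Differential Equations 7 (1982), 77--116.

\bibitem{FS26} R.L. Frank, R. Seiringer, Large particle number asymptotics for point-interacting bosons in the plane, arXiv:2611.06669.

\bibitem{Gri14} D.K. Gridnev, Three resonating fermions in flatland: proof of the super Efimov effect and the exact discrete spectrum asymptotics, J. Phys. A 47 (2014), 505204.

\bibitem{GH22} M. Griesemer, M. Hofacker, From short-range to contact interactions in two-dimensional many-body quantum systems, Ann. Henri Poincar\'e 23 (2022), 2769--2818.

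\bibitem{GQT21} Y. Gu, J. Quastel, L.-C. Tsai, Moments of the 2D SHE at criticality, Probab. Math. Phys. 2 (2021), 179--219.

\bibitem{Gut89} C.E. Guti\'errez, Harnack's inequality for degenerate Schr\"odinger operators, Trans. Amer. Math. Soc. 312 (1989), 403--419.

\bibitem{KM06} O.I. Kartavtsev, A.V. Malykh, Universal low-energy properties of three two-dimensional bosons, Phys. Rev. A 74 (2006), 042506.

\bibitem{MF62} R.A. Minlos, L.D. Faddeev, Comment on the problem of three particles with point interactions, Sov. Phys. JETP 14 (1962), 1315--1316.

\bibitem{Mos61} J. Moser, On Harnack's theorem for elliptic differential equations, Comm. Pure Appl. Math. 14 (1961), 577--591.

\bibitem{NN09} G. Nenciu, I. Nenciu, On confining potentials and essential self-adjointness for Schr\"odinger operators on bounded domains in $\bbR^n$, Ann. Henri Poincar\'e 10 (2009), 377--394.

\bibitem{Nis17} Y. Nishida, Semisuper Efimov effect of two-dimensional bosons at a three-body resonance, Phys. Rev. Lett. 118 (2017), 230601.

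\bibitem{OS79} Yu.N. Ovchinnikov, I.M. Sigal, Number of bound states of three-body systems and Efimov's effect, Ann. Phys. 123 (1979), 274--295.

\bibitem{Tho35} L.H. Thomas, The interaction between a neutron and a proton and the structure of H$^3$, Phys. Rev. 47 (1935), 903--909.

\end{thebibliography}

\end{document}
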